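\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{palatino}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\dfn}[1]{{\em #1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator\tb{tb}
\DeclareMathOperator\tbb{\overline{\tb}}
\DeclareMathOperator\Int{int}

\begin{document}

\title{The possible widths of a knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the contact width of a non-trivial knot is always attained by a solid torus, and so is rational, and that every rational number is the width of some knot in the standard contact $3$-sphere. This settles the width conjecture of Etnyre, Li, and Tosun. As they predicted, the width exceeds the maximal Thurston-Bennequin invariant by $1$ only for the unknot. Contrary to their prediction, the difference takes every rational value in $[0,1)$, both among non-slice knots and among non-trivial Lagrangian slice knots. We also give applications to non-thickenable tori.
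\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

How thick a neighborhood a knot can have in a contact manifold governs the Legendrian and transverse knot theory of its cables \cite{CEM24, EH05}, as well as the surgeries one can perform on its transverse representatives \cite{Etnyre25}. Etnyre and Honda \cite{EH05} measured this thickness by the \dfn{width}
\[
w(K)=\sup_N s(N).
\]
Here $N$ runs over the solid tori with convex boundary in the knot type $K$, and $s(N)$ is the slope of the dividing curves on $\partial N$, with the Seifert longitude having slope $0$ and the meridian slope $\infty$. They observed that $\tbb(K)\leq w(K)\leq \tbb(K)+1$, where $\tbb$ is the maximal Thurston-Bennequin invariant, and that the unknot has $\tbb=-1$ and $w=0$.

The equality $w=\tbb$ is known for several families of knots in $(S^3,\xi_{std})$. These include negative torus knots and their iterated cables \cite{EH05, LaFountain10} and, by work of Etnyre, Li, and Tosun \cite{ELT}, non-trivial $L$-space knots with $\tbb=2g-1$ and most sufficiently negative cables. Non-trivial knots with $w>\tbb$ came out of a construction of Yasui \cite{Yasui16}, as developed by McCullough \cite{McCullough23} and by Chakraborty, Etnyre, and Min \cite{CEM24}. All of those examples are \dfn{Lagrangian slice}, meaning that some Legendrian representative bounds a Lagrangian disk in $B^4$. This led Etnyre, Li, and Tosun to conjecture \cite[Conjecture~1.5]{ELT} that
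\begin{itemize}
\item[(a)] $w(K)=\tbb(K)$ if $K$ is not Lagrangian slice, and
\item[(b)] $\tbb(K)<w(K)<\tbb(K)+1$ if $K$ is non-trivial and Lagrangian slice.
\end{itemize}
They also pointed out that it was not known whether the supremum is attained in Yasui's examples.

In this paper we determine exactly which numbers are widths. The first result says that the unknot is the only knot for which the supremum is not a maximum.

\begin{theorem}\label{attained}
Let $K$ be a null-homologous knot in a closed tight contact $3$-manifold, and suppose that $K$ does not bound a disk. Then some solid torus in the knot type $K$ has convex boundary with dividing slope $w(K)$. In particular,
\[
w(K)\in\Q \qquad\text{and}\qquad \tbb(K)=\lfloor w(K)\rfloor .
\]
\end{theorem}

The proof adapts the normal surface method of Colin, Giroux, and Honda \cite{CGH09} to a sequence of solid tori with varying slopes. The new ingredient is an identity relating the change in slope to the Euler characteristic of a surface in the knot exterior. It shows that the slopes can increase forever only if the exterior contains a compressing disk.

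The second result says that there is no other restriction on the width.

\begin{theorem}\label{realize}
For every $s\in\Q$ there is a non-trivial knot $K_s$ in $(S^3,\xi_{std})$ with $w(K_s)=s$. If $-1\leq s<0$, then $K_s$ can be taken to be Lagrangian slice.
\end{theorem}

The knot $K_s$ is a band sum of a knot $K_0$, of width greater than $s$, with a ribbon knot that runs along a cable of $K_0$. A solid torus of slope $s$ is produced by Yasui's method. The point of the construction is that thickening $K_0$ past slope $s$ forces the cable, and with it the ribbon knot, to become very thin.

Together the two theorems show that (a) and the first inequality in (b) are false, and that the second inequality in (b) is true.

\begin{corollary}\label{conj}
For knots in $(S^3,\xi_{std})$ the following hold.
\begin{enumerate}
\item $w(K)=\tbb(K)+1$ if and only if $K$ is the unknot.
\item The set of values of $w-\tbb$ on knots that are not smoothly slice is $\Q\cap[0,1)$.
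\item The set of values of $w-\tbb$ on non-trivial Lagrangian slice knots is also $\Q\cap[0,1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{attained}, $w(K)-\tbb(K)$ is the fractional part of the rational number $w(K)$ whenever $K$ is non-trivial. This gives (1). For (2), take $K_s$ with $0\leq s<1$. It has $\tbb=0$, so it is not slice by the slice-Bennequin inequality. For (3), take $K_s$ with $-1\leq s<0$.
\end{proof}

Although (a) fails in general, it holds when the slice-Bennequin bound on $\tbb$ is sharp. The argument is short and may be known to experts. We include it because it removes the $L$-space hypothesis from \cite[Theorem~1.1]{ELT}.

\begin{theorem}\label{genus}
If $K\subset S^3$ has smooth slice genus $g_4(K)>0$, then $w(K)\leq 2g_4(K)-1$. In particular, $w(K)=\tbb(K)$ whenever $\tbb(K)=2g_4(K)-1>0$, and hence for every non-trivial knot with $\tbb(K)=2g(K)-1$.
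\end{theorem}

We now turn to thickenings. A solid torus with convex boundary is \dfn{non-thickenable} if every such solid torus containing it, with the same core, has the same slope. Question~1.13 of \cite{ELT} asks whether a non-thickenable torus can have slope greater than $\tbb(K)$. Conjecture~1.11 of \cite{ELT} predicts that a fibered knot has non-thickenable tori exactly in the contact structure that it supports. The next result answers the question and disproves the conjecture.

\begin{theorem}\label{nonthick}
Every non-trivial knot $K$ in $(S^3,\xi_{std})$ has a non-thickenable torus of slope $w(K)$. Moreover, there is a fibered knot with $\tbb=-1$ that does not support $\xi_{std}$ and has a non-thickenable torus with slope in $[-1/2,0)$.
\end{theorem}

Our upper bound for $w(K_s)$ depends on the tori introduced by satellite operations, so the following is left open.

\begin{question}
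Is there a hyperbolic knot that is not Lagrangian slice and has $w>\tbb$?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We assume familiarity with convex surface theory as in \cite{Honda00}, and collect here the statements we need. We also use the uniqueness of the tight contact structures on $S^3$ and $S^1\times S^2$ and the Bennequin inequality \cite{Eliashberg92}. The slice-Bennequin inequality \cite{Rudolph93} says that, for a knot $K\subset S^3$, both $\tb$ and the self-linking number are at most $2g_4(K)-1$.

%------------------------------------------------------------------------
\subsection{Solid tori}
%------------------------------------------------------------------------
A \dfn{convex solid torus} is a solid torus with convex boundary. If $\lambda$ is a longitude and $\mu$ the meridian, the class $b\lambda+a\mu$ has slope $a/b$. We always view the boundary of a $3$-manifold from the outside, and ``left'' and ``right'' refer to this view. Thus $\mu\cdot\lambda=1$ on the boundary of a solid torus: when $\lambda$ points up, $\mu$ points right.

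In a tight contact manifold the following hold \cite{Giroux00, Honda00}.
\begin{itemize}
\item[(S1)] A convex solid torus $N$ has finite slope. For each rational $t\leq s(N)$ it contains a concentric convex solid torus with two dividing curves of slope $t$. When $t\in\Z$, this is a standard neighborhood of a Legendrian knot with contact framing $t$.
\item[(S2)] If $N\subset \Int N'$ are concentric convex solid tori, then $s(N)\leq s(N')$. Each rational slope strictly between these is the slope of a boundary-parallel convex torus in $N'\setminus N$ with two dividing curves.
\item[(S3)] Any two standard neighborhoods of Legendrian knots are contactomorphic after an arbitrarily small adjustment of their boundaries. One such neighborhood is a Heegaard solid torus in the tight $S^1\times S^2$.
\end{itemize}
By (S1), $\tbb(K)$ is the maximum of $\lfloor s(N)\rfloor$ over the convex solid tori $N$ in the knot type $K$. In particular,
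\begin{equation}\label{strict}
s(N)<\tbb(K)+1 .
\end{equation}

A knot type is \dfn{uniformly thick} if each solid torus representing it can be thickened to a standard neighborhood of a Legendrian representative with $\tb=\tbb$.

\begin{theorem}[Etnyre-Honda \cite{EH01, EH05}, LaFountain \cite{LaFountain10}]\label{utp}
Negative torus knots, and all of their iterated cables, are uniformly thick.
\end{theorem}

%------------------------------------------------------------------------
\subsection{Bypasses and corners}
%------------------------------------------------------------------------
The attaching arc of a bypass meets the dividing set $\Gamma$ at its endpoints and at one interior point. Items (B1), (B2), and (B4) below are in \cite{Honda00}, and (B3) is the Right-to-Life Principle of \cite{Honda02}.
\begin{itemize}
\item[(B1)] Attaching a bypass changes $\Gamma$ only near the attaching arc. If that arc is part of a longer arc $e$, the new dividing set can be drawn to meet $e$ in two fewer points.
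\item[(B2)] Suppose a convex solid torus has two dividing curves of non-integral slope $s>1$. Attaching a bypass from the outside along a ruling curve of slope $0$ or $\infty$ changes the slope to the largest Farey neighbor of $s$.
\item[(B3)] A trivial bypass can always be found in an invariant neighborhood of the surface.
\item[(B4)] When two convex surfaces meet along a Legendrian curve, their dividing sets alternate along it. Suppose the surfaces form a convex corner of a region and the corner is rounded. Then, seen from outside the region, each dividing curve turns right at the corner and joins the next dividing curve of the other surface.
\end{itemize}

%------------------------------------------------------------------------
\subsection{Band sums}\label{bands}
%------------------------------------------------------------------------
Let $L$ be an oriented two-component link in a $3$-manifold $X$. Remove a small ball about a point of each component, and identify the two boundary spheres so that the remaining arcs form an oriented knot. This is the \dfn{knotification} $L^\sharp\subset X\# (S^1\times S^2)$.

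Let $L_\beta$ be the oriented band sum of the two components along a band $\beta$, and let $\eta$ be a small circle linking the band. Then $0$-surgery on $\eta$ turns $L_\beta$ into $L^\sharp$. To see this, shrink the band by an ambient isotopy, after which $\eta$ is the usual picture of a $1$-handle with one foot on each component. Conversely, an integral surgery on the dual knot $\eta^*$ amounts to a $1/n$-surgery on $\eta$. So it turns $L^\sharp$ into $L_{\beta'}\subset X$, where $\beta'$ is $\beta$ with some number of full twists added. These identifications are the identity on $\partial X$. They preserve the Seifert framing, when there is one, since $\eta$ has linking number $0$ with $L_\beta$.

The following is the mechanism behind Yasui's examples \cite{Yasui16}; see also \cite{McCullough23}.

\begin{lemma}\label{yasui}
Let $L\subset S^3$, and suppose $L^\sharp$ is the core of a convex solid torus $W$ in the tight $S^1\times S^2$. Then full twists can be added to any band $\beta$ so that the resulting band sum is the core of a convex solid torus of slope $s(W)$ in $(S^3,\xi_{std})$.
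\end{lemma}

\begin{proof}
Make $\eta^*$ Legendrian in the complement of $W$ and perform Legendrian surgery on it. The result is $S^3$ with a Stein fillable contact structure, which must be $\xi_{std}$, and it contains $W$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Restrictions on the width}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorems~\ref{attained} and~\ref{genus}. We first show that, on the boundary of a tight ball, the dividing curve must spiral across any arc that admits no bypass. This is a version of the control on holonomy in \cite{CGH09}.

\begin{lemma}\label{spiral}
Let $P$ be a tight ball with convex boundary and dividing curve $\Gamma_P$. Let $e\subset\partial P$ be an oriented arc meeting $\Gamma_P$ transversely at $p_1,\ldots,p_n$, in this order. Suppose no subarc $[p_i,p_{i+2}]$ is the attaching arc of a bypass in $P$. Then the points occur on $\Gamma_P$ in the cyclic order
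\[
p_1,\ p_3,\ p_5,\ \ldots,\ p_6,\ p_4,\ p_2,
\]
and for $i\leq n-2$ the arc $\gamma_i$ of $\Gamma_P\setminus e$ that leaves $p_i$ on the left of $e$ ends at $p_{i+2}$.
\end{lemma}

\begin{proof}
Up to orientation-preserving diffeomorphism, an attaching arc can meet a connected dividing set on a sphere in two ways. Leave its first point along $\Gamma_P$ to the left. The arc has type I if we reach its third point before its second, and type II otherwise. A bypass attached from the inside is trivial for one type and disconnects $\Gamma_P$ for the other. By (B3) and Giroux's criterion, there is one type for which a bypass in $P$ always exists, and for the other type it never does.

To see which is which, take a standard neighborhood of a Legendrian knot, and choose $\lambda$ so that the dividing slope is a large negative integer. A ruling curve in the class $\lambda$ has the same contact framing as the Legendrian core. This framing is maximal in the solid torus, so the ruling curve admits no bypass there. Cutting along a convex meridional disk gives a tight ball, and the attaching arcs on the ruling curve far from the cut have type I. So bypasses exist for type II, and every $[p_i,p_{i+2}]$ has type I.

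Orient $\Gamma_P$ so that it crosses $e$ to the left at the odd points, and hence to the right at the even points. We have shown that $p_{i+2}$ lies on the oriented arc of $\Gamma_P$ from $p_i$ to $p_{i+1}$ if $i$ is odd, and on the arc from $p_{i+1}$ to $p_i$ if $i$ is even. These arcs are therefore nested, and both conclusions follow.
\end{proof}

Two consequences will be used. First, $p_i$ and $p_{i+1}$ are joined by an arc of $\Gamma_P\setminus e$ only when $i=1$ or $i=n-1$. Second, for $i\leq n-3$ the arcs $\gamma_i$, $\gamma_{i+1}$, $[p_i,p_{i+1}]$, and $[p_{i+2},p_{i+3}]$ bound a rectangle $Q_i$ whose interior misses $\Gamma_P\cup e$.

We can now show that the width of a non-trivial knot is attained.

\begin{proof}[Proof of Theorem~\ref{attained}]
Denote the ambient manifold by $(M,\xi)$. The number $r=w(K)$ is finite by the Bennequin inequality. Suppose that no convex solid torus in the knot type has slope $r$. Changing the longitude shifts all slopes by an integer, so we may assume $r>1$.

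Consider the largest fraction less than $r$ with denominator at most $k$. The next fraction with denominator at most $k$ is a Farey neighbor of it and is at least $r$. Passing to a subsequence, we obtain non-integral reduced fractions $s_k=a_k/b_k>1$, with $b_k>0$, which strictly increase to $r$ and each of which has a Farey neighbor that is at least $r$. By (S1), each $s_k$ is the slope of a convex solid torus in the knot type $K$ with two dividing curves. By (B2), such a solid torus admits no bypass from the outside along a ruling curve of slope $0$ or $\infty$.

We reach a contradiction in four steps. Throughout, \dfn{bounded} means bounded independently of $k$.

\smallskip
\noindent{\bf Step 1:} Cutting the exterior into two balls. Let $N$ be a tubular neighborhood of $K$, with boundary $T$ and exterior $X$. Fix a disk $E\subset T$ and set $T_0=T\setminus\Int E$. Using a tunnel system for $K$, choose a handlebody $H_1\subset X$ with $H_1\cap T=E$ such that the closure $H_2$ of $X\setminus H_1$ is also a handlebody. Then $\Sigma=\partial H_2$ is the union of $T_0$ and $\Sigma_1=\partial H_1\setminus\Int E$.

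Choose disks that cut $H_i$ into a ball $P_i$, with those for $H_1$ disjoint from $E$. We call these disks, together with $E$, the \dfn{cutting disks}. The cutting disks and $\Sigma$ divide $M$ into three \dfn{pieces} $P_1$, $P_2$, and $N$.

Let $e_0$ and $e_\infty$ be disjoint properly embedded arcs in $T_0$ of slopes $0$ and $\infty$. Regarding $T_0$ as a thin neighborhood of its spine, we may assume the boundaries of the disks for $H_2$ meet $T_0$ in parallel copies of $e_0$ and $e_\infty$. Put the boundaries of the cutting disks in general position. Let $G\subset\Sigma$ be the graph formed by these curves, the arcs $e_0$ and $e_\infty$, and enough further edges in $\Sigma_1$ to make all complementary regions disks. These regions and the cutting disks are the \dfn{faces}. Every face appears on $\partial P_1$ or $\partial P_2$. None of this depends on $k$.

Take two parallel curves of slope $s_k$ on $T$, one missing $E$ and the other crossing it once, and orient both in the class $b_k\lambda+a_k\mu$. Let $\Gamma^k$ be their intersection with $T_0$. We position $\Gamma^k$ to cross each edge of slope $0$ exactly $2a_k-1$ times and each edge of slope $\infty$ exactly $2b_k-1$ times, with all crossings of an edge in the same direction. This is what straight lines on a flat torus do when $E$ is very small.

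A \dfn{$k$-configuration} is a contact structure isotopic to $\xi$ for which $\Sigma$ is convex, together with a dividing set $\Gamma$ that is transverse to $G$ and satisfies $\Gamma\cap T_0=\Gamma^k$. To obtain one, realize $N$ with two dividing curves of slope $s_k$, and attach a standard neighborhood of a Legendrian spine of $H_1$ that is joined to the dividing set of $T$ by a Legendrian arc. For each $k$, fix a $k$-configuration that minimizes $|\Gamma\cap G|$.

By tightness, the boundary of every cutting disk meets $\Gamma$. Working on a parallel copy of $\Sigma$ on each side, Legendrian realize these curves, make the disks convex, cut along them, and round the corners. Each $P_i$ becomes a tight ball with convex boundary. Since $E$ has a single dividing arc, $N$ becomes a convex solid torus whose dividing set $\Gamma_T$ consists of two curves of slope $s_k$. We draw the rounded dividing sets so that they agree with $\Gamma$ on the faces in $\Sigma$.

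We claim that every edge $e$ of $\partial P_1$ or $\partial P_2$ satisfies the hypothesis of Lemma~\ref{spiral}. An edge in $\partial E$ meets $\Gamma$ at most twice, so there is nothing to check. For any other edge, push $e$ slightly into an adjacent face in $\Sigma$, so that a bypass along it is a bypass for $\Sigma$. If $e$ lies in $\Sigma_1$, attaching the bypass gives, by (B1), a $k$-configuration with smaller $|\Gamma\cap G|$. If $e$ lies in $T_0$, the bypass is attached to $N$ from the outside along an arc of a ruling curve of slope $0$ or $\infty$. Both are impossible, and the claim follows.

\smallskip
\noindent{\bf Step 2:} Decomposing the dividing curves into spirals. Two dividing arcs in a face are \dfn{parallel} if they cobound a rectangle whose other two sides lie in the interiors of edges. A \dfn{bundle} is a maximal family of parallel arcs. By the first consequence of Lemma~\ref{spiral}, each face has a bounded number of outermost arcs. It also has a bounded number of vertices, so it has a bounded number of bundles. After passing to a subsequence, the bundles are arranged in the same way for all $k$. Let $x_k(B)$ be the number of arcs in the bundle $B$.

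A system of disjoint closed curves on the boundary of a piece is \dfn{carried} if it crosses the faces in arcs that run along bundles. It is determined up to isotopy by its \dfn{weights}, the numbers of times it runs along each bundle.

Let $P$ be $P_1$ or $P_2$. The edges and $\Gamma_P$ cut $\partial P$ into \dfn{tiles}. A tile is \dfn{regular} if it lies between two consecutive arcs of a bundle, neither of which is first or last in that bundle. Only a bounded number of tiles are not regular. For an edge $e$, with rectangles $Q_i$ as above, a \dfn{spiral} is a union $Q_i\cup\cdots\cup Q_j$, with $j\geq i+2$, that consists of regular tiles. The arcs $\gamma_i,\ldots,\gamma_{j+1}$ then run through the same sequence of bundles, say $\ell$ of them, and the spiral is an annulus
\[
\big([0,\ell]\times[i,j+1]\big)\big/\,(\ell,t)\sim(0,t+2).
\]
In this model, the edges are the segments with integral first coordinate, and $\Gamma_P$ consists of the segments with integral second coordinate. The core of the annulus is a carried curve that runs through the same sequence of bundles.

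Each edge $e'$ crosses a spiral at most once. Indeed, start at the lowest point of a segment of $e'$ in the spiral and follow $\Gamma_P$ once around the annulus. We return to that segment two points higher, and by Lemma~\ref{spiral} this is the first return to $e'$. Hence $\ell$ is bounded. It follows that there are only finitely many possible cores, and that the boundary of a spiral meets a bounded number of tiles.

We now select disjoint spirals, treating the edges of $\partial P$ one at a time. When we reach $e$, call a tile \dfn{blocked} if it is not regular or if it meets the boundary of a spiral already selected. By induction, the number of blocked tiles is bounded. Each tile lies in at most one of the rectangles $Q_i$ of $e$, so the rectangles containing no blocked tile form a bounded number of maximal consecutive runs. Discard the runs with fewer than three rectangles. Each remaining run is a spiral missing the boundaries of the earlier ones. So it either lies inside one of them or is disjoint from all of them, and in the latter case we select it.

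This produces a bounded number of disjoint spirals containing all but a bounded number of the points where $\Gamma_P$ meets the edges. They therefore contain all but a bounded number of the dividing arcs. Replace each selected spiral $Q_i\cup\cdots\cup Q_j$ by $j-i+2$ parallel copies of its core, and do this for both balls. The result is a carried system $\Delta_k$ on $\partial P_1\sqcup\partial P_2$ whose weights differ from $x_k$ by a bounded amount.

\smallskip
\noindent{\bf Step 3:} Building a surface. Pass to a subsequence along which the difference between $x_k$ and the weights of $\Delta_k$ is constant, and the multiplicity in $\Delta_k$ of each possible core is non-decreasing. Fix two indices $k<l$ in this subsequence and set $y=x_l-x_k$. On $\partial P_1\sqcup\partial P_2$, the function $y$ gives the weights of a union of components of $\Delta_l$. In particular $y\geq0$. Moreover, $y$ vanishes on each bundle with an end on $\partial E$, since an edge that meets $\Gamma$ at most twice cannot cross a spiral.

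Draw $y(B)$ arcs along each bundle $B$. The faces at any edge contribute equal numbers of endpoints, so we may match these in order. On $\partial P_1$ and $\partial P_2$ the arcs form copies of cores of spirals of the $l$-configuration. Cap these curves with disjoint disks in $P_1$ and $P_2$. We obtain a properly embedded surface $S\subset X$, possibly disconnected or non-orientable, with $\partial S\subset T_0$.

Orient $\partial S$ in the direction of the arcs of $\Gamma^l$ that it follows. It then crosses each edge in $T_0$ in only one direction, so all of its components are essential in $T$. Counting crossings with $e_\infty$ and $e_0$ gives
\begin{equation}\label{bdry}
[\partial S]=2(b_l-b_k)\lambda+2(a_l-a_k)\mu .
\end{equation}

\smallskip
\noindent{\bf Step 4:} The Euler characteristic. We work in the $l$-configuration, with $\Gamma_T$ oriented so that $[\Gamma_T]=2b_l\lambda+2a_l\mu$. We will show that every component $S'$ of $S$ satisfies
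\begin{equation}\label{euler}
[\Gamma_T]\cdot[\partial S']=-2\chi(S').
\end{equation}

For each arc of $S'$ in a face, choose a dividing arc in the corresponding bundle that is neither first nor last. Let $\delta$ be one of the curves of $S'$ on the boundary of a piece. We can travel around $\delta$ by following the chosen dividing arcs and stepping along each edge from the end of one to the start of the next. Measure a step in gaps between consecutive points of the dividing set, counted positively to the left. Let $d(\delta)$ be the sum of the steps. This does not depend on the direction of travel. Nor does it depend on the choices, since changing one chosen arc changes two consecutive steps by opposite amounts.

If $\delta\subset\partial P_1\sqcup\partial P_2$, then $\delta$ is the core of a spiral, and we may compute $d(\delta)$ by following one arc $\gamma_i$. There is then a single step, from $p_{i+2}$ back to $p_i$, and it goes to the left. So $d(\delta)=2$. If $\delta\subset T$, the steps count the signed crossings of $\Gamma_T$ by a push-off of the path, so $d(\delta)=[\Gamma_T]\cdot[\delta]$. Thus, if $S'$ is made of $f$ disks, the sum over its curves on all three pieces is
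\begin{equation}\label{first}
\sum_\delta d(\delta)=2f+[\Gamma_T]\cdot[\partial S'].
\end{equation}

We now compute the same sum one point of $S'\cap G$ at a time. Put a coordinate on the edge through such a point so that the points of $\Gamma$ are consecutive integers. Before rounding, the dividing arcs of a cutting disk then end at half-integers. There are $m$ faces at the edge, where $m=3$ if the edge lies on a cutting disk and $m=2$ otherwise. Let $t_1,\ldots,t_m$ be the coordinates of the ends of the chosen arcs in these faces, in counterclockwise order as seen from the positive end of the edge. The wedge between the $i$th and $(i+1)$st faces lies in one of the pieces, and the step taken there is $t_i-t_{i+1}$, with indices modulo $m$, unless the wedge is a rounded corner. At a rounded corner the dividing curve itself moves half a gap to the right, by (B4), so the step is $t_i-t_{i+1}+\frac12$. There are no rounded corners when $m=2$, and there are two when $m=3$. So the point contributes $0$ or $1$, respectively.

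If $S'$ meets the cutting disks in $c$ arcs, it follows that $\sum_\delta d(\delta)=2c$. Cutting $S'$ along the circles $S'\cap\Sigma$ and these $c$ arcs leaves $f$ disks, so $\chi(S')=f-c$. Comparing with \eqref{first} gives \eqref{euler}.

Since $K$ is null-homologous and does not bound a disk, $T$ is incompressible in $X$. So every component of $S$ with non-empty boundary has $\chi\leq0$. Summing \eqref{euler} over these components and using \eqref{bdry}, we get
\[
0\leq[\Gamma_T]\cdot[\partial S]=4(a_kb_l-a_lb_k)=4b_kb_l(s_k-s_l).
\]
This contradicts $s_k<s_l$, so the width is attained. It is therefore rational, and $\tbb(K)=\lfloor w(K)\rfloor$ by (S1).
\end{proof}

We next bound the width by the slice genus. As in the proof of \cite[Theorem~1.1]{ELT}, the starting point is a Legendrian divide on a thick torus.

\begin{proof}[Proof of Theorem~\ref{genus}]
Suppose $0<q/p<w(K)$, with $p$ and $q$ positive and coprime. By (S1) there is a convex torus of slope $q/p$ around $K$. A Legendrian divide on it is a cable of $K$ in the class $p\lambda+q\mu$ with $\tb=pq$. This cable bounds a surface in $B^4$ made of $p$ parallel copies of a genus $g_4(K)$ surface for $K$ and $q(p-1)$ bands. The slice-Bennequin inequality gives
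\[
pq\leq p\,(2g_4(K)-1)+q(p-1),
\]
that is, $q/p\leq 2g_4(K)-1$. This proves the bound. The other statements follow from $\tbb\leq w$ and $\tbb\leq 2g_4-1\leq 2g-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Knots with prescribed width}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section contains the proof that every rational number is a width. We need two lemmas. The first shows that a band sum along a knotted band behaves like a connected sum, even if the link is not split. Its proof follows the treatment of connected sums in \cite{EH03, EH05}.

\begin{lemma}\label{split}
Let $L=L_1\cup L_2\subset S^3$ have linking number $0$. Let $\beta$ be a band joining its components that has a left-handed trefoil tied in it locally and any number of full twists. Suppose $L_\beta$ is the core of a convex solid torus of slope $\sigma$ in $(S^3,\xi_{std})$. Then there are an integer $h\geq1$ and disjoint convex solid tori $U_1,U_2$ in $(S^3,\xi_{std})$, whose cores form the link $L$, such that
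\[
s(U_1),\,s(U_2)\in\tfrac1h\Z\qquad\text{and}\qquad \sigma\leq s(U_1)+s(U_2)+\tfrac1h .
\]
\end{lemma}

\begin{proof}
The local knot exhibits $L_\beta$ as a satellite of the left-handed trefoil with winding number $0$. The pattern is the band sum with the local knot untied, viewed in the exterior of the circle $\eta$ linking the band. We may assume that the companion solid torus contains the given convex solid torus. By Theorem~\ref{utp}, the companion thickens to a standard neighborhood of a Legendrian knot. By (S3), this embeds as a Heegaard solid torus in the tight $S^1\times S^2$. Smoothly, this is $0$-surgery on $\eta$. So $L^\sharp$ is the core of a convex solid torus of slope $\sigma$ in the tight $S^1\times S^2$.

Among the convex solid tori for $L^\sharp$ with slope at least $\sigma$, choose $U$ to minimize the geometric intersection number $2h$ of the dividing set with a meridian. By (S1), $h\geq1$. The sphere used to form $L^\sharp$ can be taken to consist of two meridional disks of $U$ and an annulus $A$ outside $U$. Make $A$ convex with boundary a pair of meridional ruling curves.

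All $2h$ dividing arcs of $A$ run from one boundary component to the other. For $h\geq2$, a boundary-parallel arc would give a bypass that thickens $U$ and lowers $h$. For $h=1$, it would leave no arc crossing $A$, and a Legendrian realization of the core of $A$ would then bound an overtwisted disk.

Let $U'$ be the union of $U$ and an invariant neighborhood of $A$, with its corners rounded. Its boundary consists of two convex tori, and its interior contains the sphere. Make the sphere convex, cut along it, and glue in two standard balls. The result is $S^3$ with a tight contact structure \cite{Colin97}, in which $U'$ has become a pair of convex solid tori $U_1,U_2$ with cores $L_1,L_2$.

The dividing set of $\partial U_i$ runs $2h$ times along the longitude, so $s(U_i)\in\frac1h\Z$. Since the linking number is $0$, the Seifert framings of $L_1$ and $L_2$ add up to that of $L^\sharp$. The two copies of $A$ make opposite contributions to $s(U_1)+s(U_2)$. The four corners are convex for the complement of $U'$, so by (B4) each contributes $-\frac1{4h}$. Hence $s(U_1)+s(U_2)=s(U)-\frac1h$, and the lemma follows. (For $h=1$ this is the usual formula for $\tb$ of a connected sum.)
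\end{proof}

The second lemma shows that a slight thickening of a solid torus can cost a cable outside it a great deal of twisting.

\begin{lemma}\label{force}
Let $q/p<a/b$ be reduced fractions with $p,b>0$, and let $U\subset(S^3,\xi_{std})$ be a convex solid torus with $s(U)>a/b$. Let $C$ be a Legendrian curve in the class $p\lambda+q\mu$ on the boundary of a concentric solid torus that contains $U$ in its interior. Then $\tb(C)<pq-p/b$.
\end{lemma}

\begin{proof}
The twisting of $C$ relative to the torus is $\tb(C)-pq$. If the conclusion fails, then after stabilizing we may assume this twisting lies in $[-p/b,0]$. We can then make the torus convex, keeping $C$ fixed and staying outside $U$. By (S2), its slope $a'/b'$, where $b'>0$, is greater than $a/b$. Hence
\[
pq-\tb(C)\geq pa'-qb'=pb'\Big(\frac{a'}{b'}-\frac qp\Big)>pb'\Big(\frac{a'}{b'}-\frac ab\Big)\geq\frac pb,
\]
which is a contradiction.
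\end{proof}

\begin{proof}[Proof of Theorem~\ref{realize}]
Write $s=a/b$ in lowest terms, with $b>0$. We construct $K_s$ in the first three steps and bound its width from above in the fourth.

\smallskip
\noindent{\bf Step 1:} A knot, its cables, and a pattern. If $s<0$, let $K_0$ be the unknot. If $s\geq0$, let $K_0$ be the cable of the left-handed trefoil in the class $2\lambda+t\mu$, for an odd integer $t>s+12$. A ruling curve on a standard neighborhood of a trefoil with $\tb=-6$ shows that $\tbb(K_0)\geq t-12$. In both cases $w(K_0)>s$. Fix concentric convex solid tori $W\subset\Int W'$ in the knot type $K_0$, each with two dividing curves of slope $s$.

There are arbitrarily large integers $p$ for which $pa-qb=1$ has an integer solution $q$. For each of them, let $C_p$ be a ruling curve of slope $q/p$ on a parallel copy of $\partial W'$ just outside $W'$. Then $q/p<s$ and $\tb(C_p)=pq-1$. For large $p$, the knot $C_p$ is a negative torus knot or an iterated cable of one, so it is uniformly thick.

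Choose an integer $j\geq1$ with
\begin{equation}\label{j}
w(K_0)-2j\leq s,
\end{equation}
and let $R=T_{2,2j+1}\# T_{2,-(2j+1)}$. By \cite{EH01, EH03},
\begin{equation}\label{R}
\tbb(R)=(2j-1)+(-4j-2)+1=-2j-2 .
\end{equation}
The knot $R$ is the pretzel knot $P(2j+1,-2j-1,0)$. Regarding the third column as a band exhibits it as a band sum of the two-component unlink $P(2j+1,-2j-1)$.

Let $V$ be the exterior of a circle linking this band, and let $Y$ denote $R$ viewed as a knot in the solid torus $V$. Then $Y$ has winding number $0$, and it is a band sum of an unlink that lies in a ball in $V$. Let $Y_n\subset V$ be the result of adding $n$ full twists to the band. The band passes once through a meridional disk that misses the unlink, so $Y_n$ is the image of $Y$ under a power of the twist of $V$ along that disk.

Give $V$ the contact structure of a standard neighborhood of a Legendrian knot. Let $\phi_p\colon V\to S^3\setminus W'$ be a contact embedding onto a small neighborhood of $C_p$. The link
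\[
L_{p,n}=K_0\cup\phi_p(Y_n)
\]
has linking number $0$, and its second component is a ribbon knot.

\smallskip
\noindent{\bf Step 2:} We find an integer $n$, independent of $p$, such that each $L_{p,n}^\sharp$ is the core of a convex solid torus of slope $s$ in the tight $S^1\times S^2$.

Let $Z$ be the contact connected sum $W'\# V$, formed at interior points of $W'\setminus W$ and of $V$. Smoothly, $Z$ contains the connected sum $K_0\# Y$. Perform $0$-surgery on a circle $\eta\subset\Int V$ linking the band of $Y$. By Section~\ref{bands}, this turns $Y$ into the knotification of an unlink, which is an unknot. So it turns the pair $(Z,K_0\# Y)$ into $(Z\#(S^1\times S^2),K_0)$, relative to the boundary, where $K_0$ is the core of $W$.

Give $Z\#(S^1\times S^2)$ the connected sum contact structure, with the sum formed away from $W$. Make $\eta^*$ Legendrian in the complement of $W$ and perform Legendrian surgery on it. The result is diffeomorphic to $Z$ relative to the boundary, and the core of $W$ has become $K_0\# Y_n$ for some integer $n$. We have not yet used $p$.

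Now attach a Weinstein $1$-handle to $B^4$ with feet at the chosen points of $W'$ and $\phi_p(V)$. The boundary is the tight $S^1\times S^2$. It contains $Z$, and $K_0\#Y_n\subset Z$ is the knot $L_{p,n}^\sharp$. The modification of $Z$ in the previous paragraph is effected by attaching another Weinstein $1$-handle and a Weinstein $2$-handle. The new boundary is again $S^1\times S^2$, it is tight because it is Stein fillable, and it contains $W$ with core $L_{p,n}^\sharp$.

\smallskip
\noindent{\bf Step 3:} The knot $K_s$. Fix this $n$. Let $\psi\colon V\to S^3$ be a smooth orientation-preserving embedding with unknotted image and $\psi(Y_n)=R$. Choose an integer $m<0$ such that $\psi$ takes the framing of $V$ that differs from the contact framing by $m$ to a negative framing of the unknot. Then fix $p$ so large that $C_p$ is uniformly thick and
\begin{equation}\label{p}
2-p/b<m .
\end{equation}

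Join the components of $L=L_{p,n}$ by a band with a left-handed trefoil tied in it. By Step~2 and Lemma~\ref{yasui}, we can add full twists to the band so that the band sum is the core of a convex solid torus of slope $s$ in $(S^3,\xi_{std})$. This band sum is $K_s$. By construction, $w(K_s)\geq s$.

\smallskip
\noindent{\bf Step 4:} The upper bound. Suppose $K_s$ is the core of a convex solid torus of slope $\sigma$. Let $h$, $U_1$, and $U_2$ be given by Lemma~\ref{split}, where $U_1$ has core $K_0$ and $U_2$ has core $\phi_p(Y_n)$.

First suppose $s(U_1)\leq s$. The core of $U_2$ is slice, so it has $\tbb\leq-1$, and $s(U_2)<0$ by \eqref{strict}. Since $s(U_2)\in\frac1h\Z$, we have $s(U_2)\leq-\frac1h$. Therefore $\sigma\leq s(U_1)\leq s$.

Now suppose $s(U_1)>s$. Choose a smooth isotopy taking a thin neighborhood of $L$ to $U_1\cup U_2$, and let $V'$ be the image of $\phi_p(V)$, perturbed to have convex boundary. Then $V'$ contains $U_2$ and misses $U_1$. By (S1), it has a Legendrian core with $\tb=\lfloor s(V')\rfloor$. This core lies, in the class $p\lambda+q\mu$, on the boundary of a concentric solid torus containing $U_1$. Lemma~\ref{force} and \eqref{p} give
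\[
s(V')<pq-p/b+1<pq-1+m<\tbb(C_p).
\]
Since $C_p$ is uniformly thick, (S2) shows that $V'$ thickens to a standard neighborhood $V''$ of a Legendrian knot with $\tb=pq-1+m$.

In the coordinates of $V$, the dividing curves of $V''$ differ from the original contact framing by $m$. By (S3) and the choice of $m$, there is a contact embedding of $V''$ in $(S^3,\xi_{std})$, as a standard neighborhood of a Legendrian unknot, in the smooth isotopy class of $\psi$. It takes $U_2$ to a convex solid torus in the knot type $R$. It preserves the slope of $U_2$, because $Y_n$ has winding number $0$. So $s(U_2)<-2j-1$ by \eqref{strict} and \eqref{R}. Using \eqref{j}, we conclude that
\[
\sigma\leq s(U_1)+s(U_2)+1<w(K_0)-2j\leq s .
\]

In both cases $\sigma\leq s$, so $w(K_s)=s$. The knot $K_s$ is non-trivial, since its width is attained, while by \eqref{strict} that of the unknot is not.

\smallskip
Finally, suppose $-1\leq s<0$. Then $K_0$ is the unknot, and $W$ has a Legendrian core with $\tb=-1$, which bounds a Lagrangian disk in $B^4$. In Steps~2 and~3 we attached two Weinstein $1$-handles and two Weinstein $2$-handles to $B^4$, all away from $W$. So the disk extends to a Lagrangian disk, bounded by a Legendrian representative of $K_s$, in a Weinstein filling of $S^3$. Every such filling is deformation equivalent to the standard ball \cite[Chapter~16]{CE12}. Hence $K_s$ is Lagrangian slice; compare \cite{CET21}.
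\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-thickenable tori}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We finish by using Theorem~\ref{attained} to find non-thickenable tori, including one of slope greater than $\tbb$ for a fibered knot that does not support $\xi_{std}$.

\begin{proof}[Proof of Theorem~\ref{nonthick}]
By (S2), a convex solid torus of slope $w(K)$ is non-thickenable. So the first statement follows from Theorem~\ref{attained}.

For the second, write the square knot as a band sum of a two-component unlink, as in the previous section. The knotification of the unlink is an unknot, which is the core of a convex solid torus of slope $-1/2$. By Lemma~\ref{yasui}, adding suitable full twists to the band gives a ribbon knot $K$ with $w(K)\geq-1/2$. Then $\tbb(K)=-1$, by (S1) and the slice-Bennequin inequality.

Hedden and Watson \cite[Theorem~1]{HW18} showed that adding full twists to the band in a band sum of a two-component unlink does not change knot Floer homology. That invariant detects genus and fiberedness \cite{Ni07, OS04}, so $K$ is fibered of genus $2$, like the square knot. If $K$ supported $\xi_{std}$, it would have a transverse representative with self-linking number $3$, which is impossible for a slice knot. Finally, $K$ is non-trivial, so it has a non-thickenable torus of slope $w(K)$, and $w(K)\in[-1/2,0)$ by \eqref{strict}.
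\end{proof}

\end{document}
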